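# Uniform sparse recovery from O(s log N) random Fourier or Toeplitz measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $O(s\log N)$ random Fourier coefficients on $\mathbb Z_N$ suffice for stable and robust recovery of all $s$-sparse vectors by $\ell_1$ minimization. This is the bound conjectured by Rudelson and Vershynin. We prove the same bound for Gaussian Toeplitz matrices, and show that these can fail the restricted isometry property at that size. The main tool is a new metric entropy estimate for sparse trigonometric polynomials.

## 1. Introduction

Sanandaji, Vincent and Wakin [1] proved that an $m\times N$ Gaussian Toeplitz matrix preserves the squared norm of one fixed $s$-sparse vector up to a factor $1\pm\delta$, except with probability $2e^{-\delta^2m/8s}$. A net argument then gives recovery of all $s$-sparse vectors, but with $m$ quadratic in $s$. The underlying question is whether convolutions and Fourier samples can match the $s\log(N/s)$ measurements needed by an unstructured Gaussian matrix.

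### Previous results

*Convolutions.* Krahmer, Mendelson and Rauhut [2] proved the restricted isometry property (RIP) for $m\gtrsim s\log^2s\,\log^2N$, for any fixed set of rows. For randomly chosen rows, Mendelson, Rauhut and Ward [3] obtained optimal recovery when $s\lesssim\sqrt{N/\log N}$, and Huang, Pang and Xu [4] obtained $s\log^2s\log N$ for bounded generators. The results [3, 4] do not cover the consecutive rows of a Toeplitz matrix.

*Fourier samples.* Candès, Romberg and Tao [5] showed that $O(s\log N)$ samples recover one fixed vector. Rudelson and Vershynin [7] conjectured that this many recover all vectors at once. After [6, 7, 8, 9], the best uniform bound is $s\log(2s)\log(2eN/s)$, due to Burstein, Iosevich and Krause [10]. That bound holds for every complex Hadamard matrix and is sharp for the Walsh matrix [11]. Any improvement must therefore use the arithmetic of $\mathbb Z_N$.

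### New results

Let $N\ge2$ and $e(x)=e^{2\pi ix}$. Put $\hat a(t)=\sum_{n\in\mathbb Z_N}a(n)e(-nt/N)$ and $Ua=N^{-1/2}\hat a$. The norms $\|\cdot\|_p$ use counting measure. For a function on $\mathbb Z_N$ we also write $\|f\|^2=N^{-1}\sum_t|f(t)|^2$. The set
$$\mathcal K_s=\{a\in\mathbb C^N:\ \|a\|_2=1,\ \|a\|_1\le\sqrt s\}$$
contains all $s$-sparse unit vectors. We consider two models.

- **(F)** $\Phi a=m^{-1/2}(\hat a(t))_{t\in\Omega}$, where $\Omega$ contains each $t\in\mathbb Z_N$ independently with probability $m/N$.
- **(T)** $\Phi=m^{-1/2}(g_{j-n})_{0\le j<m,\,0\le n<N}$, with independent standard Gaussians $g_i$. The indices lie in $\mathbb Z$ (Toeplitz) or in $\mathbb Z_N$ (circulant).

**Theorem 1.** For each $\delta\in(0,1)$ there are $C_\delta,c_\delta>0$ such that the following holds in both models. If $s\ge1$ and $C_\delta s\log N\le m\le N$, then with probability at least $1-e^{-c_\delta m/s}$,
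$$\|\Phi a\|_2^2\ge1-\delta\qquad\text{for all }a\in\mathcal K_s.$$

**Corollary 2.** If $Cs\log N\le m\le N$, then in both models the following holds with probability at least $1-e^{-cm/s}$. For all $x,y,\nu$ with $\|\Phi x-y\|_2\le\nu$, every minimizer $x^\sharp$ of $\|z\|_1$ subject to $\|\Phi z-y\|_2\le\nu$ satisfies
$$\|x-x^\sharp\|_2\le Cs^{-1/2}\min_{z\ s\text{-sparse}}\|x-z\|_1+C\nu.$$

*Proof.* Apply Theorem 1 with $9s$ and $\delta=3/4$. Let $|S|\le s$. If $\|v_S\|_2>\|v_{S^c}\|_1/(2\sqrt s)$, then $\|v\|_1\le3\sqrt s\|v\|_2$, so $\|v\|_2\le2\|\Phi v\|_2$. Thus every $v$ satisfies $\|v_S\|_2\le\|v_{S^c}\|_1/(2\sqrt s)+2\|\Phi v\|_2$. This is the robust null space property, which gives the stated bound by [12, Theorem 4.22]. ∎

Exact $\ell_1$ recovery needs $cs\log(N/s)$ rows for any matrix [12]. So Corollary 2 has the optimal order whenever $s\le N^{1-\alpha}$ with $\alpha>0$ fixed.

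For Toeplitz matrices, the two-sided version of Theorem 1 is false.

**Proposition 3.** In the Toeplitz model with $Cs\le m\le N$, with probability tending to one as $m\to\infty$, some $s$-sparse unit vector satisfies
$$\|\Phi a\|_2^2\ge c\,\frac sm\,\log m\,\log\frac ms.$$

Thus the RIP requires $m\gtrsim s\log s\log\log s$. When $N$ is polynomial in $s$, recovery needs asymptotically fewer rows than the RIP does.

Theorem 1 rests on the following deterministic result.

**Theorem 4.** For $\epsilon\in(0,1)$ and $s,K\ge1$ there is a family $\mathcal C$ of at most $N^{C_\epsilon K}$ functions such that every $s$-sparse $a$ with $\|a\|_2\le1$ has a decomposition
$$\hat a=f^\circ+u+v,\qquad f^\circ\in\mathcal C,\quad\|u\|_\infty\le\sqrt{s/K},\quad\|v\|\le\epsilon.$$

Maurey's empirical method gives this with an extra factor $\log s$ in the exponent. On $\mathbb F_2^d$ that factor cannot be removed, because there are too many subspaces.

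Section 2 uses additive combinatorics to locate the relevant positions and frequencies up to a factor quasipolynomial in $K$. Sections 3 and 4 remove that factor by sampling in position and frequency simultaneously. Sections 5 and 6 pass from Theorem 4 to Theorem 1.

**Conventions.** The letters $c,C$ denote positive absolute constants, and $\ell(K)$ denotes a function of the form $C\log^C(3K)$. All may change from line to line. An object has *cost $L$* if it is always chosen from a list of at most $N^L$ possibilities, where the list depends only on the numerical parameters. Costs add, and a string of at most $L$ residues and separators has cost $O(L)$.

## 2. Locating additive energy

Let $\mathsf E(X)=\|1_X*1_X\|_2^2$. Let $Q(X_1,\dots,X_4)$ count the solutions of $n_1+\dots+n_4=0$ with $n_i\in X_i$, and put $Q(X)=Q(X,X,X,X)$. Then $Q(X)\le\mathsf E(X)$, with equality if $X=-X$.

We use one deep result. Sanders [13, Theorem 1.1] proved that if $|A+A|\le J|A|$, then $2A-2A$ contains a coset progression $M$ of rank at most $\ell(J)$ and size at least $e^{-\ell(J)}|A|$. By Plünnecke's inequality, $|A-M|\le J^5|A|$, so some translate of $M$ contains at least $|M|/J^5$ points of $A$.

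The Balog–Szemerédi–Gowers theorem [14] says that a set $Y$ with $\mathsf E(Y)\ge|Y|^3/J$ has a subset $A$ with $|A|\ge cJ^{-C}|Y|$ and $|A+A|\le CJ^C|A|$. Since $\mathbb Z_N$ has at most $N$ subgroups, we obtain:

> **(S)** If $\mathsf E(Y)\ge|Y|^3/J$, there is a set $P$ of cost $\ell(J)$ with $|P|\le e^{\ell(J)}|Y|$ and $|P\cap Y|\ge e^{-\ell(J)}|Y|$.

**Lemma 5.** Let $s,K\ge1$ and $|S|\le s$. There is a set $S^*$ of cost $O(K)$ with $|S^*|\le se^{\ell(K)}$ and $\mathsf E(S\setminus S^*)\le s^3/K$.

*Proof.* Call $Y$ *extremal* if $Q(Y)>0$ and $Q(X)\le(|X|/|Y|)^2Q(Y)$ for all $X\subset Y$. Fix such a $Y$, and write $Q(Y)=|Y|^3/J$, so that $J\ge1$.

*Step 1: doubling a subset.* Let $X\subset Y$ have density $x=|X|/|Y|\in(0,1/648]$. We find a set $D$ of size $O(J)$ and cost $O(xJ+\sqrt J)$ such that
$$|Y\cap(-X-D)|\ge2|X|.\tag{1}$$
Put $p(n)=\mathbb P(-n-u-u'\in X)$, with $u,u'$ independent and uniform in $Y$. We claim that
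$$\sum_{n\in Y}\min\{1,192Jp(n)\}\ge8|X|.\tag{2}$$
Let $Z=\{n\in Y:192Jp(n)\ge1\}$. We may assume $|Z|<8|X|$. Extremality gives
$$Q(X,Y,Y,Y)\ge\tfrac14\big(Q(Y)-Q(Y\setminus X)\big)\ge\tfrac x4Q(Y),$$
$$Q(X,Z,Z,Z)\le Q(X\cup Z)\le81x^2Q(Y)\le\tfrac x8Q(Y).$$
Hence $Q(X,Y\setminus Z,Y,Y)\ge xQ(Y)/24$. This says that $\sum_{Y\setminus Z}p(n)\ge|X|/(24J)$, which proves (2).

Let $L=\lfloor\min\{1/x,\sqrt J\}\rfloor$. Draw $\lceil192J/L^2\rceil$ independent batches, each consisting of independent uniform points $u_1,\dots,u_L,u_1',\dots,u_L'\in Y$. Let $D$ consist of all sums $u_i+u_j'$ within a batch. It has size $O(J)$ and cost $O(J/L)$, as required.

Fix $n$, and let $W$ count the events $-n-u_i-u_j'\in X$ that occur. Then $\mu=\mathbb EW\ge192Jp(n)$. Events sharing no variable are independent. Given one event, each of the at most $2L$ events sharing exactly one variable with it has probability at most $x$. Thus $\mathbb EW^2\le\mu^2+3\mu$, and $\mathbb P(W>0)\ge\frac14\min\{1,\mu\}$. By (2), some outcome satisfies (1).

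*Step 2: covering a fixed fraction of $Y$.* Start with the set $P_0$ from (S). While $X_i=P_i\cap Y$ has density at most $1/648$, apply Step 1 to it and put $P_{i+1}=-P_i-D_i$. The densities at least double, so there are at most $\ell(J)$ steps and the densities used sum to at most $1$. The final set contains at least $|Y|/648$ points of $Y$ and has size at most $|Y|e^{\ell(J)}$. Its cost is $O(J+\ell(J)\sqrt J)=O(J)$.

*Step 3: exhaustion.* Replacing $(S,s,K)$ by $(S\cup-S,2s,8K)$, assume $S=-S$. While the uncovered part $S'$ of $S$ has $Q(S')>s^3/K$, choose $Y\subset S'$ maximizing $Q(Y)/|Y|^2$. This set is extremal and has $J\le K|Y|/s$. Apply Step 2 to it.

Over the whole process $\sum|Y|\le648s$, so $\sum J\le648K$. Let $S^*$ be the union of all the sets produced and their negatives. Then $S\setminus S^*$ is symmetric and lies in the final $S'$, so its energy is at most $s^3/K$. ∎

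**Corollary 6.** Let $a$ be $s$-sparse with $\|a\|_2\le1$, and let $K\ge1$. There is a set $S^*$ of cost $O(K)$ and size at most $se^{\ell(K)}$ such that $\|U(a-a1_{S^*})\|_4^4\le Cs/(KN)$. The same holds for $U^*$.

*Proof.* Let $S_0=\{0<\sqrt s|a|\le1\}$ and $S_j=\{2^{j-1}<\sqrt s|a|\le2^j\}$ for $j\ge1$. Then $|S_j|\le s_j=4^{1-j}s$. Apply Lemma 5 to each nonempty $S_j$ with $K_j=2^{-j}K$, taking $S_j^*=\emptyset$ if $K_j<1$. Put $S^*=\bigcup S_j^*$. Since $\|Ub\|_4^4=\|b*b\|_2^2/N$,
$$\|U(a1_{S_j\setminus S^*})\|_4^4\le\frac{16^j}{s^2N}\cdot\frac{s_j^3}{K_j}=\frac{64\cdot2^{-j}s}{KN}.$$
Sum the fourth roots. ∎

## 3. Sampling errors are almost orthogonal

We use a version of Maurey's sampling. Let $y$ be $r$-sparse with $\|y\|_2\le1$. On its support put
$$q(t)=\tfrac12\big(|y(t)|^2+1/r\big),\qquad b(t)=\frac{y(t)}{q(t)\sqrt r}.$$
Give the remaining probability to a dummy symbol, at which $b=0$. Then
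$$|b|\le1,\qquad q|b|^2\le2/r.\tag{3}$$
Draw $t_1,\dots,t_L$ independently from $q$, and let $y'=\frac{\sqrt r}L\sum_jb(t_j)1_{\{t_j\}}$. The normalized error $A=\sqrt{NL/r}\;U^*(y'-y)$ satisfies
$$A(n)=L^{-1/2}\sum_jx_n(t_j),$$
where $x_n(t)$ is $b(t)e(nt/N)$ minus its mean. Thus $|x_n|\le2$ and $\mathbb E|A(n)|^2=\mathbb E|x_n|^2\le1$.

Independently, do the same for an $s$-sparse $a$ with $\|a\|_2\le1$. This gives $q'$, $b'$, samples $n_1,\dots,n_L$, a vector $a'$, and $B=\sqrt{NL/s}\;U(a'-a)$.

For random sets with independent coordinates, bounds like the next one go back to Bourgain and Tzafriri; see [15]. Here the coordinates can be strongly dependent.

**Lemma 7.** Let $\eta\in(0,1)$ and $L\ge K=sr/N$. Fix sets $S^*,R^*$, put $D=|S^*||R^*|/N$, and assume $K\ge C_\eta\log^8(3+D)$. With probability at least $3/4$, the submatrix of $U$ with rows $\{t\in R^*:|B(t)|>1/\eta\}$ and columns $\{n\in S^*:|A(n)|>1/\eta\}$ has operator norm at most $C\eta$.

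*Proof.* Let $\phi(z)=\min\{1,\eta^2|z|^2\}$, and define the random matrix
$$M=\operatorname{diag}(1_{S^*}\phi(A))+U^*\operatorname{diag}(1_{R^*}\phi(B))U,\qquad0\preceq M\preceq2I.$$
For orthogonal projections $P,P'$, the eigenvalues of $P+P'$ above $1$ are the numbers $1+\sigma$, with $\sigma$ a nonzero singular value of $PP'$. It therefore suffices to show that $\|M\|_{\rm op}\le1+C\eta$ with probability at least $3/4$.

Let $\mathcal H$ be the $L^2$ space of $\mathbb C^N$-valued functions of the $2L$ samples. In this proof, $\|\cdot\|$ is its norm. For a sample $i$, let $\mathbb E_i$ average over that sample, and let $\Delta_i=I-\mathbb E_i$. The Hoeffding decomposition is $\mathcal H=\bigoplus_J\mathcal H_J$, where $\Delta_i$ acts on $\mathcal H_J$ as $1_{i\in J}$. Put $\mathcal H_{\le d}=\bigoplus_{|J|\le d}\mathcal H_J$.

*Step 1: low degrees.* Suppose $d^2\le\eta\sqrt K$. We show that
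$$\langle F,MF\rangle\le(1+C\eta)\|F\|^2\qquad(F\in\mathcal H_{\le d}).\tag{4}$$
Let $X_j$ multiply the $n$th coordinate by $x_n(t_j)$. Define the contractions $V_j^+=X_j\mathbb E_j$ and $V_j^-=X_j^*\mathbb E_j$. Since $\mathbb E_jX_j\mathbb E_j=0$, we have the usual creation–annihilation decomposition
$$X_j=V_j^++(V_j^-)^*+\Delta_jX_j\Delta_j.$$
Put $\mathcal N_A=\sum_{j,\pm}V_j^\pm(V_j^\pm)^*$. Both $V_j^\pm(V_j^\pm)^*$ and $\Delta_jX_j\Delta_j$ preserve each $\mathcal H_J$, and vanish on it unless $j\in J$. For $F\in\mathcal H_{\le d}$,
$$\Big\|\sum_j(V_j^\pm)^*F\Big\|^2\le L\langle F,\mathcal N_AF\rangle,\qquad\Big\|\sum_j\Delta_jX_j\Delta_jF\Big\|\le2d\|F\|,$$
$$\Big\|\sum_jV_j^+F\Big\|^2\le\Big\|\sum_j(V_j^+)^*F\Big\|^2+L\|F\|^2.$$
The first bound is Cauchy–Schwarz. The last holds because $V_i^+$ and $(V_j^+)^*$ commute for $i\ne j$. As $d\le\sqrt L$, we get
$$\|AF\|\le3\|F\|+2\langle F,\mathcal N_AF\rangle^{1/2}.$$
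Let $\Pi_A$ be the spectral projection of $\mathcal N_A$ for $[1,\infty)$. It preserves $\mathcal H_{\le d}$. Applying the last bound to $F-\Pi_AF$ gives
$$\|\phi(A)^{1/2}F\|\le\|\Pi_AF\|+5\eta\|F\|.\tag{5}$$
The same construction for $U^*\operatorname{diag}(B)U$ gives operators $W_i^\pm,\mathcal N_B,\Pi_B$ and the analogue of (5).

We next show, for all choices of signs, that
$$\|(V_j^\pm)^*W_i^\pm\|_{\rm op}\le2/\sqrt K.\tag{6}$$
Let $\chi_t$ be modulation by $t$ and $\tau_n$ be translation by $n$. Here $\mathbb E_j,\Delta_j$ refer to the sample $t_j$, and $\mathbb E_i,\Delta_i$ to $n_i$. We have $V_j^+=\Delta_jb(t_j)\chi_{t_j}\mathbb E_j$ and $W_i^+=\Delta_ib'(n_i)\tau_{n_i}\mathbb E_i$. Hence
$$\langle V_j^+F,W_i^+G\rangle=\langle b(t_j)\chi_{t_j}F_1,\ b'(n_i)\tau_{n_i}G_1\rangle,$$
where $F_1=\Delta_i\mathbb E_jF$ and $G_1=\Delta_j\mathbb E_iG$. Fix all other samples. Then $F_1$ depends only on $n_i$, and $G_1$ only on $t_j$. Since $\tau_n^*\chi_t=e(nt/N)\chi_t\tau_n^*$, the conditional inner product equals
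$$\sum_{t,n}q(t)b(t)\,q'(n)\overline{b'(n)}\;e(nt/N)\,\big\langle\tau_n^*F_1(n),\chi_t^*G_1(t)\big\rangle_{\mathbb C^N}.$$
The matrix $(e(nt/N))$ has norm $\sqrt N$, and it has the same norm on vector-valued sequences. By (3), the sum is at most $\sqrt{2/r}\sqrt{2/s}\sqrt N=2/\sqrt K$ times the product of the conditional $L^2$ norms of $F_1$ and $G_1$. This proves (6) for two plus signs. A minus sign only conjugates a coefficient and negates $t$ or $n$.

By (6), $\mathcal N_A\mathcal N_B$ has norm at most $8d^2/\sqrt K\le8\eta$ on $\mathcal H_{\le d}$. So does $\Pi_A\Pi_B$, because $\mathcal N_A$ and $\mathcal N_B$ have contractive inverses on the ranges of $\Pi_A$ and $\Pi_B$. Thus $\|\Pi_AF\|^2+\|\Pi_BF\|^2\le(1+8\eta)\|F\|^2$. With (5), this proves (4).

Applied column by column, (4) also holds for matrix-valued $F$ with the Hilbert–Schmidt norm. Let $\mathcal D(F)=\sum_i\|\Delta_iF\|^2$. The part of $F$ of degree above $d$ has squared norm at most $\mathcal D(F)/d$. So there is an absolute $C_0\ge1$ such that, for $F\ne0$,
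$$\mathcal D(F)\le\eta^2d\|F\|^2\quad\Longrightarrow\quad\langle F,MF\rangle<x_0\|F\|^2,\qquad x_0=1+C_0\eta.\tag{7}$$

*Step 2: a test function.* The matrix $M$ is dominated by a sum of two projections whose product has squared Hilbert–Schmidt norm $D$. Hence $M$ has at most $D'=D/\eta^2$ eigenvalues above $x_0$. Put
$$p=\eta^{-1}\log(2+2\sqrt{D'}),\qquad\psi(x)=\big(e^{p(x-x_0)}-1\big)_+,\qquad\Psi=\psi+1_{(x_0,\infty)}.$$
Then $|\psi(x)-\psi(x')|^2\le p^2|x-x'|^2(\Psi(x)^2+\Psi(x')^2)$. Expanding in eigenbases of two Hermitian matrices $M,M'$ gives
$$\|\psi(M)-\psi(M')\|_{\rm HS}^2\le p^2\|M-M'\|_{\rm op}^2\big(\|\Psi(M)\|_{\rm HS}^2+\|\Psi(M')\|_{\rm HS}^2\big).$$
Redrawing one sample changes $M$ by at most $4/\sqrt L$ in operator norm. So $F=\psi(M)$ satisfies $\mathcal D(F)\le64p^2(\|F\|^2+D')$.

Take $d=\lceil128p^2/\eta^2\rceil$. The hypothesis on $K$ ensures $d^2\le\eta\sqrt K$. If $\|F\|^2>D'$, then (7) applies. But $\langle F,MF\rangle\ge x_0\|F\|^2$, because $\psi$ vanishes below $x_0$. Therefore $\mathbb E\|\psi(M)\|_{\rm HS}^2\le D'$, and
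$$\mathbb P(\|M\|_{\rm op}\ge x_0+\eta)\le D'/(e^{p\eta}-1)^2\le1/4.\qquad∎$$

## 4. Proof of Theorem 4

**Lemma 8.** Let $\eta\in(0,1)$, $s,r\ge1$ and $K=sr/N\ge1$. Let $a$ be $s$-sparse and $y$ be $r$-sparse, with $\|a\|_2,\|y\|_2\le1$. There is a set $R$ of cost $O_\eta(K)$ and size $O_\eta(r)$ such that
$$|\langle Ua,y\rangle|\le2\|y1_R\|_2+C\eta.$$

*Proof.* Rounding toward zero, we may assume that all entries of $a$ and $y$ lie in $\frac\eta N\mathbb Z[i]$. Then each sample in Section 3, together with its coefficient, has cost $O_\eta(1)$. Increasing $s$ by a factor depending on $\eta$, we may assume that $K$ is large in terms of $\eta$.

Apply Corollary 6 with $K/\eta^4$ to $a$ and to $y$, obtaining $S^*$ and $R^*$. Put $a_0=a1_{S^*}$ and $y_0=y1_{R^*}$. Hölder's inequality with exponents $4$ and $4/3$ gives $\langle Ua,y\rangle=\langle Ua_0,y_0\rangle+O(\eta)$. Also $|S^*||R^*|/N\le Ke^{\ell(K/\eta^4)}$, so Lemma 7 applies to these sets.

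Next put
$$a_1=a_01_{\{|U^*y_0|>3\eta/\sqrt s\}},\qquad y_1=y_01_{\{|Ua_1|>3\eta/\sqrt r\}}.$$
Passing to $a_1,y_1$ changes the inner product by at most $6\eta$. Sample $y_0$ and $a_1$ as in Section 3 with $L=\lceil K/\eta^4\rceil$, obtaining $y'$ and $a'$. Then
$$|U^*(y'-y_0)|\le\eta^2|A|/\sqrt s,\qquad|U(a'-a_1)|\le\eta^2|B|/\sqrt r.$$
The sets
$$S'=\{n\in S^*:|U^*y'(n)|>2\eta/\sqrt s\},\qquad R'=\{t\in R^*:|Ua'(t)|>2\eta/\sqrt r\}$$
have cost $O_\eta(K)$. Put $a_2=a_11_{S'}$ and $y_2=y_11_{R'}$.

A point $n\in\operatorname{supp}a_1$ is missed by $S'$ only if $|A(n)|>1/\eta$, which has probability at most $\eta^2$. The same holds for $y_1$ and $R'$. So with probability at least $3/4$ we have $\|a_1-a_2\|_2^2+\|y_1-y_2\|_2^2\le8\eta^2$. Fix an outcome for which this and the conclusion of Lemma 7 both hold.

Let $S_0=\{|U^*y_0|>\eta/\sqrt s\}$ and $R_0=\{|Ua_1|>\eta/\sqrt r\}$. Then $|A|>1/\eta$ on $S'\setminus S_0$, and $|B|>1/\eta$ on $R'\setminus R_0$. Hence
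$$|S_0|\le s/\eta^2,\qquad|R_0|\le r/\eta^2,\qquad\|U_{R'\setminus R_0,\;S'\setminus S_0}\|_{\rm op}\le C\eta.\tag{8}$$
The pair $(S_0,R_0)$ need not have small cost. However, let $(S_1,R_1)$ be the *lexicographically first* pair satisfying (8). It is determined by $(S',R')$, so it has cost $O_\eta(K)$. Applying (8) to this pair gives
$$|\langle Ua,y\rangle|\le|\langle U(a_21_{S_1}),y_2\rangle|+\|y1_{R_1}\|_2+C\eta.\tag{9}$$

The dual Sudakov inequality [16] says that, for any norm $\|\cdot\|_*$, the Euclidean unit ball has a $\rho$-net of size at most $\exp(C\rho^{-2}(\mathbb E\|g\|_*)^2)$, where $g$ is standard Gaussian. On $\mathbb C^{S_1}$ we have $(\mathbb E\|Ug\|_\infty)^2\le C|S_1|N^{-1}\log N$. So there is a vector $z$ of cost $O_\eta(K)$ with $\|z\|_2\le1$ and $\|U(a_21_{S_1}-z)\|_\infty\le\eta/\sqrt r$.

The set $R_2=\{|Uz|>\eta/\sqrt r\}$ has size at most $r/\eta^2$. The first term on the right of (9) is at most $\|y1_{R_2}\|_2+2\eta$. Take $R=R_1\cup R_2$. ∎

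*Proof of Theorem 4.* We may assume $s\le N$. Put $r=KN/s$ and $\Gamma=\{|\hat a|>\sqrt{s/K}\}$, so that $|\Gamma|\le r$. Start with $R=\emptyset$.

Suppose $y=1_{\Gamma\setminus R}Ua$ has $\|y\|_2>\epsilon/2$. Since $\langle Ua,y\rangle=\|y\|_2^2$, Lemma 8 with $\eta=c\epsilon^2$ gives a set on which $y$ has norm at least $\epsilon^2/16$. Add this set to $R$ and repeat. After at most $256\epsilon^{-4}$ steps we have $\|1_{\Gamma\setminus R}Ua\|_2\le\epsilon/2$. The set $R$ has cost $O_\epsilon(K)$ and size $O_\epsilon(r)$.

Sampling $a$ with $L$ samples gives $\mathbb E\|1_RU(a'-a)\|_2^2\le s|R|/(NL)=O_\epsilon(K/L)$. Rounding $a$ first and taking $L=O_\epsilon(K)$, we obtain $a'$ of cost $O_\epsilon(K)$ with $\|1_RU(a'-a)\|_2\le\epsilon/2$. Take $f^\circ=1_R\widehat{a'}$ and $u=1_{(\Gamma\cup R)^c}\hat a$. ∎

## 5. One entropy budget for all scales

Using Theorem 4 separately at each scale would lose a factor $\log s$. We avoid this through convexity, in the spirit of Talagrand's ellipsoid theorem and of the single potential used in [10].

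We use the standard martingale cotype and type inequalities [17]. For a finite martingale $(Z_k)$ in $\mathbb C^N$ with last term $Z$, and for $1<p\le2\le q<\infty$,
$$\sum_k\mathbb E\|Z_{k+1}-Z_k\|_p^2\le\frac C{p-1}\mathbb E\|Z\|_p^2,\qquad\mathbb E\|Z-Z_0\|_q^2\le Cq\sum_k\mathbb E\|Z_{k+1}-Z_k\|_q^2.\tag{10}$$
By comparison of norms, they also hold for $p=1$ and $q=\infty$ with constant $C\log N$.

Write $\mathsf H$ for Shannon entropy, and put $\lambda_k=2^{-k}\sqrt s$.

**Lemma 9.** Let $a$ be a random element of $\mathcal K_s$ taking finitely many values. Let $f=\hat a$ and $\epsilon\in(0,1)$. There are a filtration $(\mathcal F_k)_{k\ge0}$ contained in $\sigma(a)$ and a $\sigma(a)$-measurable function $h$ such that, with $h_k=\mathbb E[h\mid\mathcal F_k]$,
$$\sum_k\lambda_k^2\,\mathsf H(\mathcal F_k)\le C_\epsilon s\log N,\qquad\mathbb E\|f-h\|^2\le C\epsilon^2,$$
$$\|h_0\|_\infty\le\lambda_0,\qquad\|h-h_k\|_\infty\le4\lambda_k.$$

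*Proof.* Define $|||\hat b|||^2=\|b\|_2^2+s^{-1/3}\|b\|_{3/2}^2$. Hölder's inequality gives $|||f|||^2\le2$. Outside its $s'=\lceil s\epsilon^{-6}\rceil$ largest entries, a vector $b$ has $\ell_2$ norm at most $(s')^{-1/6}\|b\|_{3/2}\le\epsilon|||\hat b|||$.

Apply Theorem 4 with sparsity $s'$ and $K=js'/s$, where $j\ge1$ is an integer, and rescale. It follows that every function $d$ with $|||d|||^2\le j\lambda^2/s$ can be written as
$$d=d^\circ+u+v,\qquad\|u\|_\infty\le\lambda,\quad\|v\|^2\le4\epsilon^2j\lambda^2/s,\tag{11}$$
where $d^\circ$ has cost $O_\epsilon(j)$. For a random $d$, take $j=1+\lfloor s|||d|||^2/\lambda^2\rfloor$. Encoding $j$ in unary shows that
$$\mathsf H(d^\circ)\le\Lambda\,\mathbb Ej,\qquad\Lambda=C_\epsilon\log N.$$

Put $\beta_k=\epsilon^2\lambda_k^2/(s\Lambda)$, and let $\mathcal F_{-1}$ be trivial. Among the finitely many σ-fields between $\mathcal F_{k-1}$ and $\sigma(a)$, let $\mathcal F_k$ maximize
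$$\mathbb E\big\|\mathbb E[f\mid\mathcal F]\big\|^2-\beta_k\mathsf H(\mathcal F).$$
Write $f_k=\mathbb E[f\mid\mathcal F_k]$. Since $\beta_k\to0$, we have $f_k=f$ for large $k$. Comparing $\mathcal F_k$ with $\mathcal F_{k-1}$ and summing gives $\sum_k\beta_k(\mathsf H(\mathcal F_k)-\mathsf H(\mathcal F_{k-1}))\le1$. Hence $\sum_k\beta_k\mathsf H(\mathcal F_k)\le4/3$, which is the entropy bound.

Decompose $d_k=f_{k+1}-f_k$ as in (11), with $\lambda=\lambda_k$. By (10) with $p=2$ and $p=3/2$,
$$\sum_k\lambda_k^2\,\mathbb Ej_k/s\le\tfrac43+\sum_k\mathbb E|||d_k|||^2\le C.\tag{12}$$
Let $\mathcal G_k=\mathcal F_k\vee\sigma(d_k^\circ)\subset\mathcal F_{k+1}$. Comparing $\mathcal F_k$ with $\mathcal G_k$ gives
$$\mathbb E\big\|\mathbb E[d_k\mid\mathcal G_k]\big\|^2\le\beta_k\mathsf H(d_k^\circ)\le\epsilon^2\lambda_k^2\,\mathbb Ej_k/s.$$
The functions $d_k'=u_k-\mathbb E[u_k\mid\mathcal G_k]$ are martingale differences for $(\mathcal F_k)$, and are bounded by $2\lambda_k$. Moreover
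$$d_k-d_k'=\mathbb E[d_k\mid\mathcal G_k]+\big(v_k-\mathbb E[v_k\mid\mathcal G_k]\big),$$
so $\mathbb E\|d_k-d_k'\|^2\le5\epsilon^2\lambda_k^2\,\mathbb Ej_k/s$.

Put $h=f_0+\sum_kd_k'$. The two uniform bounds follow at once. The bound on $f-h$ follows from (12) and the orthogonality of martingale differences. ∎

## 6. Proof of Theorem 1

### 6.1 Common setup

Suppose the conclusion fails with probability greater than $e^{-c_\delta m/s}$. Choose the first violating vector in a countable dense subset of $\mathcal K_s$, and discard an event of sufficiently small probability. We obtain an event $\mathcal B$ with $\mathbb P(\mathcal B)>e^{-c_\delta m/s}$, and on it a random $a\in\mathcal K_s$ that takes finitely many values and satisfies $\|\Phi a\|_2^2<1-\delta$.

**From now on, $\mathbb E$ and $\mathsf H$ refer to the law conditioned on $\mathcal B$**, while $\mathbb P$ is the original law. We will show that $\mathbb E\|\Phi a\|_2^2>1-\delta$, a contradiction.

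Apply Lemma 9 with a small $\epsilon=\epsilon(\delta)\le1/12$. Put $w_k=\lambda_k/\epsilon$ and $I_k=\mathsf H(\mathcal F_k)+\log(1/\mathbb P(\mathcal B))$. Thus $I_k$ is the mean of $\log(1/\mathbb P(\alpha))$ over the atoms $\alpha$ of $\mathcal F_k$. For suitable $C_\delta$ and $c_\delta$,
$$\sum_kw_k^2I_k\le\epsilon^2m,\qquad s\log N\le\epsilon^2m.\tag{13}$$

*Stopping.* In each model we will have seminorms $(\sigma_\xi)_{\xi\in\Xi}$ with $\sigma_\xi(u)\le\|u\|_\infty$ and $|\Xi|^{-1}\sum_\xi\sigma_\xi(u)^2\le\|u\|^2$. Let $k(\xi)$ be the first $k$ for which $\sigma_\xi(h_k)\ge w_k$ or $w_k\le1$. Put
$$\Xi_k=\{\xi:k(\xi)=k\},\qquad w(\xi)=w_{k(\xi)},\qquad h^\xi=h_{k(\xi)}.$$
The set $\Xi_k$ is $\mathcal F_k$-measurable. Lemma 9 and the minimality of $k(\xi)$ give
$$\|h-h^\xi\|_\infty\le4\epsilon w(\xi),\qquad\sigma_\xi(h^\xi)\le3w(\xi),\qquad\mathbb E\sum_\xi w(\xi)^2\le C|\Xi|.\tag{14}$$
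The last bound follows from $w(\xi)\le1+2\sigma_\xi(h)$.

*Exposure.* Let $(\zeta_t)$ be independent under $\mathbb P$. Let $(\mathcal F_k')$ be a filtration of finite σ-fields on $\mathcal B$, and let $T_k$ be disjoint $\mathcal F_k'$-measurable index sets. Reveal $\mathcal F_0'$, then the $\zeta_t$ with $t\in T_0$ in increasing order, then $\mathcal F_1'$, and so on. Let $D_t$ be the relative entropy of the conditional law of $\zeta_t$, just before it is revealed, with respect to its original law. Then
$$\mathbb E\sum_{t\in T_k}D_t\le\mathsf H(\mathcal F_k')+\log(1/\mathbb P(\mathcal B)).\tag{15}$$
Indeed, on an atom $\alpha$ of $\mathcal F_k'$ the sets $T_0,\dots,T_k$ are fixed, and $\mathbb P(\cdot\mid\alpha)$ has relative entropy $\log(1/\mathbb P(\alpha))$. The chain rule for relative entropy gives (15).

### 6.2 Fourier samples

Take $\Xi=\mathbb Z_N$ and $\sigma_t(u)=|u(t)|$. Expose $\zeta_t=1_{t\in\Omega}$ with $\mathcal F_k'=\mathcal F_k$ and $T_k=\Xi_k$. Let $F^-(t)$ and $F^+(t)$ be the conditional means of $f(t)$ just before and just after $\zeta_t$ is revealed. Let $\pi_t$ be the conditional mean of $\zeta_t$ just before. Write
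$$[u]^2=\frac1m\,\mathbb E\sum_t\zeta_t|u(t)|^2,$$
so that $[f]^2=\mathbb E\|\Phi a\|_2^2$.

Jensen's inequality gives $[f]\ge[F^+]$. The conditional means of $a$ along the exposure form a martingale, and $|F^+(t)-F^-(t)|$ is at most the $\ell_1$ norm of the corresponding increment. By (10) with $p=1$, and by (13),
$$[F^+-F^-]^2\le Cs\log N/m\le C\epsilon^2.$$

Let $G=\min\{|F^-|,3w\}$. Squared Hellinger distance is at most relative entropy, so $(\sqrt{\pi_t}-\sqrt{m/N})^2\le D_t$. By (13), (15) and the triangle inequality,
$$[F^-]\ge\Big(\frac1m\mathbb E\sum_t\pi_tG(t)^2\Big)^{1/2}\ge(\mathbb E\|G\|^2)^{1/2}-3\epsilon.$$

Finally, put $h^*(t)=h_{k(t)}(t)$. Lemma 9 and (14) give $\mathbb E\|f-h^*\|^2\le C\epsilon^2$. The value $h^*(t)$ is known before $\zeta_t$ is revealed, so Jensen's inequality gives $\mathbb E\|F^--h^*\|^2\le C\epsilon^2$. Since $|h^*|\le3w$, we have $|h^*|\le G+|F^--h^*|$. Hence $(\mathbb E\|G\|^2)^{1/2}\ge1-C\epsilon$.

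Altogether $[f]\ge1-C\epsilon$, which is the desired contradiction for small $\epsilon$.

### 6.3 Toeplitz and circulant matrices

The Toeplitz matrix consists of $N$ columns of the circulant model on $\mathbb Z_{2N}$. So it suffices to treat the circulant model. In this subsection, constants may depend on $\delta$ but not on $\epsilon$.

Fix a smooth $\varphi:[0,1]\to[0,1]$, compactly supported in $(0,1)$, such that $\rho=m^{-1}\sum_{j<m}\varphi(j/m)^2\ge1-\delta/4$ for all large $m$. Let $\gamma=Ug$. For $\xi\in\Xi=\mathbb Z_m$, define
$$\kappa_\xi(t)=\frac1{\sqrt{mN}}\sum_{j=0}^{m-1}\varphi\Big(\frac jm\Big)e\Big(\frac{jt}N-\frac{j\xi}m\Big),\qquad Y_\xi(u)=\sum_t\kappa_\xi(t)\gamma_tu(t).$$
The vector $(Y_\xi(f))_\xi$ is the unitary Fourier transform on $\mathbb Z_m$ of $\varphi(j/m)(g*a)(j)$. Hence
$$\|\Phi a\|_2^2\ge\frac1m\sum_\xi|Y_\xi(f)|^2.\tag{16}$$

Let $\sigma_\xi(u)^2=\sum_t|\kappa_\xi(t)u(t)|^2$. For a fixed $u$, this is the variance of $Y_\xi(u)$ under $\mathbb P$. Parseval's identity gives $\sigma_\xi(u)\le\|u\|_\infty$ and $m^{-1}\sum_\xi\sigma_\xi(u)^2=\rho\|u\|^2$. So (14) applies.

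The blocks $B_\xi=\{0\le t<N:\lfloor mt/N\rfloor=\xi\}$ have size at most $2N/m$. For $-m/2<d\le m/2$, summing by parts twice gives
$$|\kappa_\xi(t)|\le C\theta_d\sqrt{m/N}\quad(t\in B_{\xi+d}),\qquad\theta_d=(1+|d|)^{-2}.\tag{17}$$
Put $T_{k,d}=\bigcup_{\xi\in\Xi_k}B_{\xi+d}$. For each fixed $d$, these sets partition $\mathbb Z_N$.

Choose $R$ with $27/R^2\le\delta/4$. We prove the two estimates
$$\frac1m\mathbb E\sum_\xi\min\{|Y_\xi(h^\xi)|,Rw(\xi)\}^2\ge1-\frac\delta2-C\epsilon,\tag{18}$$
$$\frac1m\mathbb E\sum_\xi w(\xi)\,|Y_\xi(f-h^\xi)|\le C\epsilon.\tag{19}$$
The map $z\mapsto\min\{|z|,Rw\}^2$ is $2Rw$-Lipschitz. So (16), (18) and (19) give $\mathbb E\|\Phi a\|_2^2\ge1-\delta/2-C\epsilon$, the desired contradiction.

*Proof of (18).* On an atom $\alpha$ of $\mathcal F_k$, both $\Xi_k$ and $h_k$ are fixed. With these values, consider
$$Z_\alpha(g)=\sum_{\xi\in\Xi_k}\min\{|Y_\xi(h_k)|,Rw_k\}^2.$$
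We have $\min\{|z|,b\}^2\ge|z|^2-|z|^4/b^2$, and the fourth absolute moment of $Y_\xi(h_k)$ under $\mathbb P$ is at most $3\sigma_\xi(h_k)^4$. By (14), the mean of $Z_\alpha$ under $\mathbb P$ is at least $(1-\delta/4)\sum_{\xi\in\Xi_k}\sigma_\xi(h_k)^2$.

By (17) and Cauchy–Schwarz, $Z_\alpha$ has Lipschitz constant at most
$$L_\alpha=Cw_k\sqrt m\sum_d\theta_d\,\|h_k1_{T_{k,d}}\|.$$
By Gaussian concentration, conditioning on $\alpha$ lowers its mean by at most $L_\alpha\sqrt{2\log(1/\mathbb P(\alpha))}$. Average over $\alpha$ and sum over $k$. The total loss is at most
$$C\sqrt m\sum_d\theta_d\Big(\sum_kw_k^2I_k\Big)^{1/2}\Big(\sum_k\mathbb E\|h_k1_{T_{k,d}}\|^2\Big)^{1/2}\le C\epsilon m.$$
Here Jensen's inequality bounds the last sum by $\mathbb E\|h\|^2\le C$. Finally, Lemma 9 and (14) give $m^{-1}\mathbb E\sum_\xi\sigma_\xi(h^\xi)^2\ge\rho-C\epsilon$. This proves (18).

*Proof of (19).* Split $\gamma$ into four parts: its real and imaginary parts, each restricted to $0\le t\le N/2$ or to $N/2<t<N$. Under $\mathbb P$, each part is a family $(\zeta_t)$ of independent centered real Gaussians of variance at most $1$, some of them zero. Fix one part and one $d$, and put
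$$Y_\xi'=\sum_{t\in B_{\xi+d}}\kappa_\xi(t)\zeta_t\,(f-h^\xi)(t).$$
Since $\sum_d\theta_d\le C$, it suffices to show that $\mathbb E\sum_\xi w(\xi)|Y_\xi'|\le C\theta_d\epsilon m$.

Choose $\omega_\xi\in\{\pm1,\pm i\}$ with $|Y_\xi'|\le2\operatorname{Re}(\omega_\xi Y_\xi')$. Let $\mathcal F_k'$ be generated by $\mathcal F_k$ and the $\omega_\xi$ with $k(\xi)\le k$. Then
$$\mathsf H(\mathcal F_k')\le\mathsf H(\mathcal F_k)+\log4\sum_{j\le k}\mathbb E|\Xi_j|.$$
Expose $(\zeta_t)$ with this filtration and the sets $T_{k,d}$. By (13), (14) and (15),
$$\sum_kw_k^2\;\mathbb E\sum_{t\in T_{k,d}}D_t\le Cm.$$

For $t\in B_{\xi+d}$, put $z_t=w(\xi)\omega_\xi\kappa_\xi(t)$ and $h^*(t)=h^\xi(t)$. Both are known before $\zeta_t$ is revealed. The last display, (14) and (17) give
$$\mathbb E\sum_t|z_t|^2\le C\theta_d^2m,\qquad\mathbb E\sum_t|z_t|^2D_t\le C\theta_d^2\frac{m^2}N,\qquad\mathbb E\|f-h^*\|^2\le C\epsilon^2.\tag{20}$$
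We must bound $\mathbb E\sum_tz_t\zeta_t(f-h^*)(t)$.

Let $\mu_t$ be the conditional mean of $\zeta_t$ just before it is revealed. The variational formula for relative entropy, tested on linear functions and on $x^2/4$, shows that $\mu_t^2\le2D_t$ and that the conditional variance is at most $C(1+D_t)$. By Cauchy–Schwarz and (20),
$$\Big|\mathbb E\sum_tz_t\mu_t(f-h^*)(t)\Big|\le C\theta_d\frac m{\sqrt N}\cdot\epsilon\sqrt N=C\theta_d\epsilon m.$$
Next, $\mathbb E\sum_tz_t(\zeta_t-\mu_t)h^*(t)=0$, because the summands are martingale differences. Finally, $\|a\|_1\le\sqrt s$ and (10) with $q=\infty$ give
$$\begin{aligned}\Big|\mathbb E\sum_tz_t(\zeta_t-\mu_t)f(t)\Big|&\le\sqrt s\;\mathbb E\max_n\Big|\sum_tz_t(\zeta_t-\mu_t)e(-nt/N)\Big|\\&\le C\Big(s\log N\;\mathbb E\sum_t|z_t|^2(1+D_t)\Big)^{1/2}\le C\theta_d\epsilon m.\end{aligned}$$
The last step uses (13), (20) and $m\le N$. This proves (19) and completes the proof of Theorem 1. ∎

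## 7. Proof of Proposition 3

For $\xi\in\mathbb Z_m$ and $0\le n<m$, put
$$G_\xi(n)=\sum_{j=0}^{m-1}g_{j-n}\,e(\xi(j-n)/m).$$
The difference $G_\xi(n)-G_\xi(0)$ is a sum of $2n$ Gaussians with unimodular coefficients. So with probability $1-o(1)$, for all $\xi$ and $n$,
$$|G_\xi(0)|\le C\sqrt{m\log m},\qquad|G_\xi(n)-G_\xi(0)|\le C\sqrt{n\log m}.$$
The variables $\operatorname{Re}G_\xi(0)$, $0<\xi<m/2$, are independent $N(0,m/2)$. Each exceeds $\frac12\sqrt{m\log m}$ with probability $m^{-1/4-o(1)}$. So with probability $1-o(1)$, at least $\log m$ of them do.

Fix a small absolute $\epsilon>0$. Choose $k=\lfloor c\log(m/s)\rfloor\ge1$ such frequencies $\xi_1,\dots,\xi_k$. By the pigeonhole principle, at least $\epsilon m(\epsilon/8)^k$ integers $0\le n\le\epsilon m$ satisfy $|e(\xi_ln/m)-1|\le\epsilon$ for every $l$. This number is at least $s$ when $c$ is small and $m/s$ is large. Let $S$ consist of $s$ of these integers.

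The vector $y_j=\sum_le(\xi_lj/m)$ has $\|y\|_2^2=km$. For $n\in S$,
$$\operatorname{Re}(\Phi^{\mathsf T}y)_n=m^{-1/2}\operatorname{Re}\sum_le(\xi_ln/m)G_{\xi_l}(n)\ge\frac k4\sqrt{\log m}.$$
Hence the columns of $\Phi$ indexed by $S$ form a matrix of squared operator norm at least $sk\log m/(16m)$. ∎

## 8. Remarks

In Theorem 4 and in model (F), cyclicity was used only to count subgroups in (S). An abelian group of order $N$ with $d$ generators has at most $N^d$ subgroups. The same proof therefore gives uniform recovery from $O(ds\log N)$ Fourier samples on any such group. This covers two- and three-dimensional Fourier imaging with $O(s\log N)$ samples, and it is consistent with the Walsh lower bound [11].

We do not prove the upper restricted isometry inequality in model (F) at $m\asymp s\log N$; recovery does not need it. In model (T), the proof uses both the Gaussian law and the fact that the rows are consecutive.
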